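\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amssymb,mathrsfs}
\usepackage[breaklinks]{hyperref}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\subset}{\subseteq}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\DD}{\mathcal D}
\newcommand{\UU}{\mathcal U}
\newcommand{\RR}{\mathcal R}
\newcommand{\J}{\mathsf J}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eqdef}{\stackrel{\mathrm{def}}{=}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Sharp discretization]{Doubly exponential grids and the sharp form of Bourgain's discretization theorem}
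\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how fine a net in the unit ball of an $n$-dimensional normed space $X$ must be for its bi-Lipschitz distortion in every infinite dimensional Banach space $Y$ to be comparable to that of $X$. In the worst case, the required mesh $\delta$ satisfies $\log\log(1/\delta)\asymp n$. Specifically, for every $K\ge 2$ there is $c>0$ such that for all large $n$ one can find $X$ and $Y$ for which the grid $\{1,\ldots,m\}^n\subset X$ with $m=\lceil\exp(e^{cn})\rceil$ embeds into $Y$ with distortion $1+1/K$, while $X$ requires distortion at least $K$. Conversely, a mesh of $\exp(-e^{O(n)})$ always suffices, which improves Bourgain's bound $\exp(-n^{O(n)})$.
\end{abstract}

\maketitle

\section{Introduction}

This article solves Bourgain's discretization problem, which asks for the scale at which a discrete subset of a finite dimensional normed space becomes as hard to embed as the whole space. Bourgain~\cite{Bou87} showed that this happens at a scale that depends only on the dimension. His theorem is a quantitative form of Ribe's rigidity theorem~\cite{Rib76}, and his bound is roughly doubly exponential. Whether it can be improved was asked by Giladi, Naor and Schechtman~\cite{GNS12}.

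For classical spaces the scale is polynomial in the dimension. In particular, Naor~\cite{Nao16} computed it for embeddings of $\ell_q^n$ into $L_p$ when $2<q<p<\infty$, as a consequence of the sharp metric $X_p$ inequality. We shall show that in general it is doubly exponential. Most of the work goes into the construction of an example. We also improve Bourgain's bound so that it matches this example.

\subsection{Geometric statements}
The distortion $c_Y(\MM)$ of a metric space $(\MM,d)$ in a Banach space $Y$ is the infimal $D\ge 1$ such that some $f:\MM\to Y$ satisfies $d(x,y)\le \|f(x)-f(y)\|_Y\le Dd(x,y)$ for all $x,y\in \MM$. All spaces are real. A $\delta$-net is a maximal $\delta$-separated subset. We write $[m]=\{1,\ldots,m\}$, and $|x|$ is the Euclidean norm of $x\in\R^n$. If $X=(\R^n,\|\cdot\|_X)$, then $B_X$ is its unit ball and $[m]_X^n$ is the grid $[m]^n$ with the metric of $X$.

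For $\e\in(0,1)$, the \emph{discretization modulus} $\delta_{X\hookrightarrow Y}(\e)$ of~\cite{GNS12} is the supremum of those $\delta\in (0,1)$ for which every $\delta$-net $\NN$ of $B_X$ satisfies
$$
c_Y(\NN)\ge (1-\e)c_Y(X).
$$
Let $\delta_n(\e)$ be the infimum of $\delta_{X\hookrightarrow Y}(\e)$ over all $n$-dimensional $X$ and all infinite dimensional $Y$.

\begin{theorem}[Sharp evaluation of the discretization modulus]\label{thm:sharp}
For every $\e\in(0,1)$ and all sufficiently large $n$,
$$
\log\log \frac{1}{\delta_n(\e)}\asymp_\e n.
$$
\end{theorem}

Here $a\lesssim b$ and $a=O(b)$ mean that $a$ is at most a universal constant multiple of $b$, and $a\asymp b$ means that $a\lesssim b\lesssim a$. A subscript names a parameter on which the constants may depend.

To our knowledge, the best earlier estimates were
$$
\exp\big(-n^{O(n)}\big)\le \delta_n(1/2)\lesssim \frac1n\qquad (n\ge 2).
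$$
The first is Bourgain's theorem, and the second comes from $X=\ell_1^n$ and $Y=\ell_2$; see~\cite{GNS12} for both. More is known for special targets. One has $\delta_{X\hookrightarrow L_p}(1/2)\gtrsim n^{-5/2}$ by~\cite{GNS12}. If $2<q<p<\infty$, then the $L_p$ distortion of $[m]^n\subset \ell_q^n$ reaches the order of $c_{L_p}(\ell_q^n)$ at $m\asymp n^{(p-q)/(q(p-2))}$, as conjectured in~\cite{NS16} and proved in~\cite{Nao16}. Nets of polynomial mesh also suffice for the dimension lower bounds of~\cite{NR26}. An approach to uniformly convex targets through affine approximation was developed in~\cite{LN13,HLN16,HN19}.

Theorem~\ref{thm:sharp} combines the next two results. The first shows that an almost isometric embedding of a doubly exponential grid need not yield any good embedding of the ambient space.

\begin{theorem}[Doubly exponential grids]\label{thm:grid}
There is a universal constant $C$ with the following property. Suppose that $K,m\ge 2$ and $n\ge 1$ are integers that satisfy
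\begin{equation}\label{eq:assumption}
n\ge CK^{30}\log(n+\log m).
\end{equation}
Then there are a normed space $X=(\R^n,\|\cdot\|_X)$ with $\frac{1}{4K}|\cdot|\le \|\cdot\|_X\le |\cdot|$ and an infinite dimensional Banach space $Y$ such that
$$
c_Y\big([m]_X^n\big)\le 1+\frac1K\qquad\text{and}\qquad K\le c_Y(X)\le 4K.
$$
\end{theorem}

The gap can thus be a power of the dimension. For instance, when $n$ is large the grid of side $\lceil\exp(e^{\sqrt n})\rceil$ can have distortion $1+o(1)$ in a space in which $X$ has distortion of order $n^{1/62}$.

\begin{theorem}[Improved discretization theorem]\label{thm:upper}
If $\dim X=n$, $\dim Y=\infty$ and $\e\in (0,1/2]$, then
$$
\delta_{X\hookrightarrow Y}(\e)\ge \exp\big(-\e^{-O(n)}\big).
$$
\end{theorem}

To deduce Theorem~\ref{thm:sharp}, fix an integer $K>3/(1-\e)$ and put $m=\lceil \exp(\exp(n/(2CK^{30})))\rceil$. For large $n$, Theorem~\ref{thm:grid} provides $X$ and $Y$. Since $B_X\subset[-4K,4K]^n$, every point of $B_X$ is within distance $\eta=4K\sqrt n/(m-1)$ of a fixed homothetic copy of $[m]^n$. If $\delta\ge 6\eta$, then rounding a $\delta$-net $\NN$ of $B_X$ to this copy has distortion at most $2$. So $c_Y(\NN)\le 3<(1-\e)c_Y(X)$, and therefore $\delta_n(\e)\le 6\eta$. The reverse estimate is Theorem~\ref{thm:upper}, because $\delta_n(\e)$ is nondecreasing in $\e$.

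\begin{remark}
We have not optimized the dependence on $K$ or $\e$. The spaces in Theorem~\ref{thm:grid} are constructed at random, and we do not determine the discretization modulus for targets with a prescribed modulus of uniform convexity.
\end{remark}

\subsection{Test functions with gaps and a theorem on linear operators}\label{sec:setup}
We now describe the main ingredient of Theorem~\ref{thm:grid}. Fix $K,m,n$ that satisfy~\eqref{eq:assumption} with $C=3\cdot 192^{15}$. Until the end of Section~\ref{sec:blind} we write
$$
\alpha\eqdef\frac1{4K},\qquad t\eqdef\frac{12}{\alpha^2},\qquad \gamma\eqdef \frac1{t^6},\qquad L\eqdef n+\lceil\log_2m\rceil.
$$
Thus $t\ge 768$ is an even integer, $2^L\ge m\sqrt n$, and
\begin{equation}\label{eq:sizes}
L\ge n\ge t^{15}\log L\ge t^{15}.
\end{equation}
Put $\MM=[m]^n$, $\RR=\{1,2,4,\ldots,2^L\}$ and $\UU=\{-n^{-1/2},n^{-1/2}\}^n$. In these sections, Lipschitz constants and the closed balls $B(z,r)$ are Euclidean. By Hoeffding's inequality and~\eqref{eq:sizes}, a uniformly random $u\in\UU$ satisfies
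\begin{equation}\label{eq:hoeffding}
\forall\, v\in\R^n,\qquad \Pr\big[|\langle u,v\rangle|>\gamma|v|\big]\le \beta\eqdef 2e^{-\gamma^2n/2}\le L^{-10t^2}.
\end{equation}

For $r\in \RR$ and $a\in [t^3]$, consider the periodic set of \emph{gaps}
$$
H(r,a)\eqdef r\Big(\Z+\Big[\frac{a}{t^3},\frac{a+2}{t^3}\Big]\Big)\subset\R.
$$
Every interval of length at most $r/t^3$ lies in $H(r,a)$ for some $a$. A \emph{pattern} is a subset $\tau$ of $\RR\times[t^3]$ with at most $t^2$ elements. The number $P$ of patterns satisfies
\begin{equation}\label{eq:patterns}
P\le \big(1+(L+1)t^3\big)^{t^2}\le L^{2t^2}.
\end{equation}
For a pattern $\tau$ and $r\in\RR$, let $\phi_{\tau,r}:\R\to\R$ be the primitive, vanishing at $0$, of the indicator of
$$
\R\smallsetminus\bigcup\big\{H(r',a):\ (r',a)\in\tau\ \text{and}\ r'\le r\big\}.
$$
Given also $u\in \UU$ and $z\in\MM$, write $\varphi(x)=\phi_{\tau,r}(\langle u,x\rangle)$ and define a \emph{test function} on $\R^n$ by
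\begin{equation}\label{eq:test}
h_{u,\tau,z,r}(x)\eqdef\min\Big\{|\varphi(x)-\varphi(z)|,\ \Big(2r-\frac{|x-z|}{t}\Big)_{\!+}\Big\}.
\end{equation}
It is $1$-Lipschitz and vanishes outside $B(z,2tr)$.

We shall also need a modification of these functions. Let $w\in\MM$ and $r'\in\RR$, put $s=4t^2r'$, and let $x_0\in\MM\cap B(w,2s)$. The \emph{flattening} of~\eqref{eq:test} at $(w,r',x_0)$ is obtained by keeping the constant $\varphi(z)$ and replacing $\varphi(x)$ by
\begin{equation}\label{eq:flatten}
\varphi(x_0)+\chi(x)\big(\varphi(x)-\varphi(x_0)\big),\qquad\text{where}\qquad \chi(x)=\min\Big\{1,\Big(\frac{|x-w|}{s}-1\Big)_{\!+}\Big\}.
\end{equation}
Let $\DD$ consist of all test functions and all of their flattenings. Let $\GG$ consist of those functions of the form $\frac16\sum_{i=1}^t\pm g_i$, with $g_1,\ldots,g_t\in\DD$, that are $1$-Lipschitz on $\R^n$.

Let $\FF$ be the space of all $\mu:\MM\to\R$ with $\sum_x\mu(x)=0$, and write $\mu(h)=\sum_x\mu(x)h(x)$. The Lipschitz-free norm $\|\mu\|_\FF$ is the supremum of $\mu(h)$ over all $1$-Lipschitz $h:\R^n\to\R$. By duality, its unit ball is the convex hull of the \emph{molecules} $(\1_x-\1_y)/|x-y|$, where $x,y\in\MM$ are distinct. It dominates the seminorms
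$$
\|\mu\|_{u,\tau}\eqdef\max_{z\in\MM,\, r\in\RR}|\mu(h_{u,\tau,z,r})|\qquad\text{and}\qquad \|\mu\|_\GG\eqdef\max_{g\in\GG}|\mu(g)|.
$$
Call a linear operator $S:\R^n\to\FF$ \emph{admissible} if
$$
\forall\, v\in\R^n,\qquad \|Sv\|_\GG\le \frac{|v|}{\alpha}\qquad\text{and}\qquad \|Sv\|_\FF\le L^3|v|.
$$

Whatever the pattern is, the seminorm $\|\cdot\|_{u,\tau}$ detects the increments of the nonlinear map $x\mapsto\1_x$ in the direction $u$, at all scales (Lemma~\ref{lem:separate} below). Linear maps behave differently.

\begin{theorem}[Linear operators fall into the gaps]\label{thm:blind}
If $S$ is admissible, then for at least half of the vectors $u\in\UU$ there is a pattern $\tau$ such that $\|Su\|_{u,\tau}\le\alpha$.
\end{theorem}

The number of patterns in~\eqref{eq:patterns} is only polynomial in the number of scales. Since $\R^n$ has exponentially many almost orthogonal directions, we can assign each pattern to many directions even when there are exponentially many scales. This accounts for the double exponential.

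\subsubsection{Related work and sources of the method}
Godefroy and Kalton~\cite{GK03} proved that a separable Banach space embeds linearly and isometrically into its Lipschitz-free space, by averaging derivatives of the canonical embedding. Such averages are the model for the operators in Theorem~\ref{thm:blind}. We pass from one operator to all operators by a random choice of the norm and a union bound, in the manner of Gluskin~\cite{Glu81}. The union bound relies on Maurey's empirical method~\cite{Pis81} and on the embedding of transportation norms into $\ell_1$ of Charikar~\cite{Cha02} and Indyk and Thaper~\cite{IT03}.

The proof of Theorem~\ref{thm:upper} keeps the two steps of Bourgain's argument~\cite{Bou87,Beg99,GNS12}. One smooths the embedding of the net, and then uses the monotonicity across scales of the averaged norms of directional derivatives. Bourgain treats all directions at once by summing over a net of the sphere of size $n^{O(n)}$. Our new ingredient is Lemma~\ref{lem:bodies}, which uses the Brunn--Minkowski inequality to reduce this cost to $e^{O(n)}$.

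\section{Deduction of Theorem~\ref{thm:grid} from Theorem~\ref{thm:blind}}

We begin with three lemmas. The first will give the embedding of the grid.

\begin{lemma}\label{lem:separate}
Let $u\in\UU$, let $\tau$ be a pattern, and let $x,z\in\MM$ be distinct. Put $\ell=|\langle u,x-z\rangle|$. Then $\|\1_x-\1_z\|_{u,\tau}\le\max\{\ell,\alpha|x-z|\}$. If $\ell\ge\alpha|x-z|$, then also $\|\1_x-\1_z\|_{u,\tau}\ge(1-\alpha)\ell$.
\end{lemma}

\begin{proof}
The upper bound follows from~\eqref{eq:test}, as $1/t\le\alpha$. For the lower bound, choose $r\in\RR$ with $r/2<|x-z|\le r$. Then $\ell\le r\le 2\ell/\alpha$. If $r'\le r$, then $H(r',a)$ meets an interval of length $\ell$ in measure at most $2(\ell+r)/t^3$. Hence
$$
|\varphi(x)-\varphi(z)|\ge \ell-\frac{2(\ell+r)}{t}\ge \ell-\frac{6\ell}{\alpha t}\ge(1-\alpha)\ell.
$$
Also $2r-|x-z|/t\ge\ell$. So $h_{u,\tau,z,r}(x)\ge(1-\alpha)\ell$, while $h_{u,\tau,z,r}(z)=0$.
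\end{proof}

The next lemma is from~\cite{Cha02,IT03}. We include its short proof.

\begin{lemma}\label{lem:l1}
There is a linear map $\J:\FF\to\ell_1$ with $\|\J\mu\|_1\le\|\mu\|_\FF\le 4L^2\|\J\mu\|_1$ for all $\mu\in\FF$.
\end{lemma}

\begin{proof}
Let $s$ be uniform on $\{0,\ldots,2^L-1\}^n$, and put $\pi_l(x)=2^l\lfloor 2^{-l}(x+s)\rfloor-s$, with the integer part taken in each coordinate. The quantity
$$
W(\mu)\eqdef\E\sum_{l=0}^L2^l\sum_{y\in\Z^n}\Big|\sum_{x\in\MM:\ \pi_l(x)=y}\mu(x)\Big|
$$
is the $\ell_1$ norm of a linear image of $\mu$. Since $\Pr[\pi_l(x)\ne\pi_l(x')]\le 2^{-l}\sqrt n|x-x'|$, it is at most $4L\sqrt n$ on each molecule. Thus $W(\mu)\le 4L\sqrt n\|\mu\|_\FF$.

On $\MM$, the map $\pi_0$ is the identity and $\pi_{L+1}$ is constant. Moreover, $\pi_{l+1}(x)$ is determined by $\pi_l(x)$ and lies within $2^l\sqrt n$ of it. So every $1$-Lipschitz $h$ satisfies
$$
\mu(h)=\E\sum_{l=0}^L\mu(h\circ\pi_l-h\circ\pi_{l+1})\le\sqrt n\,W(\mu).
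$$
It remains to divide by $4L\sqrt n$ and recall that $n\le L$.
\end{proof}

\begin{lemma}\label{lem:net}
There is a set $\mathscr S$ of at most $\exp(2L^{17})$ admissible operators with the following property. For every admissible $S$ there is $S_0\in\mathscr S$ such that $|(Su-S_0u)(g)|\le\alpha$ whenever $u\in\UU$ and $g$ is a test function or a member of $\GG$.
\end{lemma}

\begin{proof}
We have $|\MM|\le 2^{L^2}$ and $|\DD|\le 2^{n+1}P|\MM|^3(L+1)^2$. By~\eqref{eq:sizes} and~\eqref{eq:patterns}, this gives $\log(2|\DD|)\le 3L^2$. Since $|\GG|\le(2|\DD|)^t$, there are at most $\frac12\exp(L^3)$ functions $g$ to consider. All of them are $1$-Lipschitz, so they take values in $[-1,1]$ on molecules.

Let $e_1,\ldots,e_n$ be the standard basis of $\R^n$. If $S$ is admissible, then $L^{-3}Se_i$ is the expectation of a random molecule. By Hoeffding's inequality, the average of $L^{14}$ independent copies differs from this expectation by more than $L^{-5}$ on a given $g$ with probability at most $2\exp(-L^4/2)$. Hence some average of $L^{14}$ molecules is within $L^{-5}$ of $L^{-3}Se_i$ on every $g$.

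Doing this for each $i\in[n]$ assigns to $S$ a list of $nL^{14}$ molecules. There are at most $|\MM|^{2nL^{14}}\le\exp(2L^{17})$ lists. If $S$ and $S_0$ receive the same list, then $|(Su-S_0u)(g)|\le 2\sqrt n/L^2\le\alpha$. Let $\mathscr S$ contain one admissible operator for each list that occurs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:grid}]
Put $k=L^{18}$ and $N=16Pk$. Then $N\le L^{3t^2}$, so $N^3\beta\le 1/e$ by~\eqref{eq:hoeffding}. Choose $u_1,\ldots,u_N\in\UU$ and patterns $\tau_1,\ldots,\tau_N$ independently and uniformly at random.

\smallskip\noindent\emph{The random choice.}
For $S_0\in\mathscr S$, consider the following seminorms on $\R^n$:
$$
p_0(v)=\alpha\|S_0v\|_\GG\qquad\text{and}\qquad p_i(v)=\|S_0v\|_{u_i,\tau_i}\quad(i\in[N]).
$$
Call a seminorm \emph{light} if it exceeds $2\alpha$ on at most $N\beta|\UU|$ points of $\UU$. Call $j\in[N]$ \emph{exposed} if there is $i\in\{0,\ldots,N\}\smallsetminus\{j\}$ such that $p_i$ is light and $p_i(u_j)>2\alpha$. We claim that, with positive probability, the following three statements hold.
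\begin{enumerate}
\item[(a)] $|\langle u_i,u_j\rangle|\le\gamma$ for all distinct $i,j\in[N]$.
\item[(b)] For every $S_0\in\mathscr S$, at least $4k$ indices $j\in[N]$ satisfy $p_j(u_j)\le\alpha$.
\item[(c)] For every $S_0\in\mathscr S$, at most $2k$ indices are exposed.
\end{enumerate}

Statement (a) fails with probability at most $N^2\beta\le1/e$. Now fix $S_0$. The events $\{p_j(u_j)\le\alpha\}$ are independent, and by Theorem~\ref{thm:blind} each has probability at least $1/(2P)$. The expected number that occur is at least $8k$. By the Chernoff bound, fewer than $4k$ occur with probability at most $e^{-k}$.

Let $E_j$ be the event that $j$ is exposed by some $i<j$. It is determined by the first $j$ pairs $(u_i,\tau_i)$. Conditionally on the first $j-1$ pairs, its probability is at most $N^2\beta$, by the definition of lightness. So the probability that at least $k$ of the events $E_j$ occur is at most $\binom Nk(N^2\beta)^k\le e^{-k}$. Revealing the pairs in reverse order gives the same bound for exposure by some $i>j$. The total probability of failure is therefore at most $1/e+3\exp(2L^{17}-L^{18})<1$. Fix a choice that satisfies (a), (b) and (c).

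\smallskip\noindent\emph{The spaces and the embedding.}
Define norms on $X=\R^n$ and $Y=\FF\oplus\ell_2$ by
\begin{align*}
\|x\|_X&\eqdef\max\Big\{\alpha|x|,\ \max_{j\in[N]}|\langle u_j,x\rangle|\Big\},\\
\|(\mu,y)\|_Y&\eqdef\max\Big\{\max_{j\in[N]}\|\mu\|_{u_j,\tau_j},\ \alpha\|\mu\|_\GG,\ \alpha\|\J\mu\|_1,\ \|y\|_2\Big\}.
\end{align*}
Then $\alpha|x|\le\|x\|_X\le|x|$, and so $c_Y(X)\le1/\alpha=4K$. Fix $o\in\MM$, regard $\R^n$ as a subspace of $\ell_2$, and put $f(x)=(\1_x-\1_o,\alpha x)$. By Lemmas~\ref{lem:separate} and~\ref{lem:l1},
$$
\forall\,x,z\in\MM,\qquad (1-\alpha)\|x-z\|_X\le\|f(x)-f(z)\|_Y\le\|x-z\|_X.
$$
Hence $c_Y([m]^n_X)\le 1/(1-\alpha)\le 1+1/K$.

\smallskip\noindent\emph{The lower bound on $c_Y(X)$.}
Since $Y$ is isomorphic to a Hilbert space, a bi-Lipschitz map from $X$ to $Y$ is differentiable almost everywhere, and its derivative obeys the same two-sided bounds. Also $\|u_j\|_X=1$ for all $j$. It therefore suffices to show that if a linear operator $A=(S,R):X\to\FF\oplus\ell_2=Y$ has norm at most $1$, then $\|Au_j\|_Y\le 4\alpha=1/K$ for some $j$.

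The operator $S$ is admissible, by the definition of $Y$, Lemma~\ref{lem:l1} and the inequality $4L^2/\alpha\le L^3$. Take $S_0$ from Lemma~\ref{lem:net}. For $u\in\UU$ and $0\le i\le N$ we have
$$
p_i(u)\le\|Au\|_Y+\alpha\le\|u\|_X+\alpha.
$$
By~\eqref{eq:hoeffding}, $\|u\|_X=\alpha$ for all but at most $N\beta|\UU|$ points $u\in\UU$. Thus all of $p_0,\ldots,p_N$ are light. By (b) and (c), at least $2k$ indices $j$ satisfy $p_i(u_j)\le2\alpha$ for every $0\le i\le N$. Let $I$ consist of exactly $\alpha^{-2}$ of them. Passing back from $S_0$ to $S$ gives
\begin{equation}\label{eq:first two}
\forall\, j\in I,\qquad \max\Big\{\max_{i\in[N]}\|Su_j\|_{u_i,\tau_i},\ \alpha\|Su_j\|_\GG\Big\}\le3\alpha.
\end{equation}

Since $\gamma|I|\le1$, statement (a) shows that every vector $v=\sum_{j\in I}\pm u_j$ satisfies $|v|^2\le 2|I|$ and $\max_i|\langle u_i,v\rangle|\le2$. Hence $\|Av\|_Y\le\|v\|_X\le2$. Average over the signs. The parallelogram identity in $\ell_2$ and the cotype $2$ inequality in $\ell_1$, whose constant is $\sqrt2$, give
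$$
\sum_{j\in I}\big(\|Ru_j\|_2^2+\alpha^2\|\J Su_j\|_1^2\big)\le4+8=12.
$$
So for some $j\in I$ both $\|Ru_j\|_2$ and $\alpha\|\J Su_j\|_1$ are at most $\sqrt{12}\,\alpha$. With~\eqref{eq:first two}, this yields $\|Au_j\|_Y\le4\alpha$.
\end{proof}

\section{Proof of Theorem~\ref{thm:blind}}\label{sec:blind}

Linearity enters only through the following lemma, in which a single measure controls $Su$ for every $u\in\UU$. Say that $(x,y)\in\MM^2$ is \emph{$u$-steep} if $|\langle u,x-y\rangle|>\gamma|x-y|$.

\begin{lemma}\label{lem:slab}
For every admissible $S$ there is a nonnegative measure $\lambda$ on $\MM$ such that
\begin{equation}\label{eq:control}
|(Su)(F)|\le\|F\|_{\mathrm{Lip}}\,\lambda\big(\{x\in\MM:\ F(x)\neq0\}\big)
\end{equation}
for every $u\in\UU$ and every Lipschitz $F:\R^n\to\R$. Moreover, at least half of the vectors $u\in\UU$ have the following property: every nonempty $E\subset\MM$ contains a point $x$ with
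\begin{equation}\label{eq:slab}
\lambda\big(\{y\in E:\ (x,y)\ \text{is $u$-steep}\}\big)\le\frac{\alpha}{12}.
\end{equation}
\end{lemma}

\begin{proof}
Write $Se_i=\sum_{x\ne y}c_i(x,y)(\1_x-\1_y)/|x-y|$, where $c_i\ge0$ and $\sum_{x\ne y} c_i(x,y)\le L^3$. Put
$$
\lambda(\{x\})=\sum_{i=1}^n\sum_{y\ne x}\big(c_i(x,y)+c_i(y,x)\big).
$$
A pair $(x,y)$ contributes to $(Su)(F)$ only if $F(x)\ne0$ or $F(y)\ne0$. This proves~\eqref{eq:control}.

We have $\lambda(\MM)\le2L^4$. By~\eqref{eq:hoeffding} and Markov's inequality, for at least half of the vectors $u$ the $u$-steep pairs have $\lambda\times\lambda$ measure at most $8L^8\beta\le(\alpha/12)^2$. Fix such a $u$. If $\lambda(E)\le\alpha/12$, then any $x\in E$ satisfies~\eqref{eq:slab}. Otherwise, the $\lambda$-average over $x\in E$ of the left hand side of~\eqref{eq:slab} is at most $(\alpha/12)^2/\lambda(E)\le\alpha/12$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:blind}]
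Fix $u$ with the property in Lemma~\ref{lem:slab}, and put $\mu=Su$. Suppose that $\|\mu\|_{u,\tau}>\alpha$ for every pattern $\tau$. We shall find $g\in\GG$ with $\mu(g)>1/\alpha$, which contradicts the admissibility of $S$.

Start with $\tau_0=\varnothing$, and proceed as follows for $i=1,\ldots,t^2$. Choose $(z_i,r_i)\in\MM\times\RR$, with $r_i$ as small as possible, such that
$$
h_i\eqdef h_{u,\tau_{i-1},z_i,r_i}\qquad\text{satisfies}\qquad|\mu(h_i)|>\alpha.
$$
Put $B_i=B(z_i,2tr_i)$, $s_i=4t^2r_i$ and $E_i=\MM\cap B(z_i,2s_i)$. Let $x_i\in E_i$ satisfy~\eqref{eq:slab} for $E=E_i$. Let $I_i$ be the closed interval with center $\langle u,x_i\rangle$ and radius $4\gamma s_i$. As $E_i$ has diameter at most $4s_i$,
\begin{equation}\label{eq:outside}
\lambda\big(\{y\in E_i:\ \langle u,y\rangle\notin I_i\}\big)\le\frac\alpha{12}.
\end{equation}
The length of $I_i$ is $32r_i/t^4\le r_i/t^3$, so $I_i\subset H(r_i,a_i)$ for some $a_i$. Set $\tau_i=\tau_{i-1}\cup\{(r_i,a_i)\}$. This does not change any test function of scale less than $r_i$. Therefore $r_1\le r_2\le\cdots\le r_{t^2}$.

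Call $i_1<\cdots<i_l$ a \emph{chain} if $B_{i_j}\cap B_{i_{j+1}}\ne\varnothing$ for all $j<l$. Label each index by the length of the longest chain that ends at it. Distinct indices with the same label have disjoint balls. Hence either $t$ of the balls are pairwise disjoint, or there is a chain of length $t$.

In the first case, let $F$ be the sum of $\operatorname{sign}(\mu(h_i))h_i$ over these $t$ indices. The summands have disjoint supports, so $F$ is $1$-Lipschitz. Thus $F/6\in\GG$ and $\mu(F/6)>t\alpha/6>1/\alpha$.

In the second case, let $i_1<\cdots<i_t$ be a chain. Since the radii are nondecreasing, for $j\le l$ every $x\in B_{i_j}$ satisfies
\begin{equation}\label{eq:nested}
|x-z_{i_l}|\le2tr_{i_l}+4t(t-1)r_{i_l}<s_{i_l}.
\end{equation}
Put $g_1=h_{i_1}$. For $l\ge2$, write $i=i_{l-1}$ and let $g_l$ be the flattening of $h_{i_l}$ at $(z_i,r_i,x_i)$. The gradient of~\eqref{eq:flatten} has norm at most $5$ almost everywhere, because $|\nabla\chi|\le1/s_i$, and $\nabla\chi$ vanishes outside $B(z_i,2s_i)$, a ball on which $|\varphi-\varphi(x_i)|\le4s_i$. Also, \eqref{eq:flatten} is constant on $B(z_i,s_i)$. Hence $g_l$ is $5$-Lipschitz, it vanishes outside $B_{i_l}$, and it is $(1/t)$-Lipschitz on $B(z_i,s_i)$.

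We next compare $g_l$ with $h_{i_l}$. They agree outside $B(z_i,2s_i)$. The pattern that defines $h_{i_l}$ contains $(r_i,a_i)$, and $r_i\le r_{i_l}$. So its function $\varphi$ satisfies $\varphi(y)=\varphi(x_i)$ whenever $\langle u,y\rangle\in I_i$, and $g_l(y)=h_{i_l}(y)$ at these points as well. By~\eqref{eq:control} and~\eqref{eq:outside},
$$
|\mu(g_l-h_{i_l})|\le6\cdot\frac{\alpha}{12}=\frac\alpha2.
$$
Consequently $|\mu(g_l)|>\alpha/2$ for every $l\in[t]$.

Let $F=\sum_{l=1}^t\operatorname{sign}(\mu(g_l))g_l$, and let $x$ be a point at which all the $g_l$ are differentiable. If $x$ lies in none of the balls $B_{i_j}$, then $\nabla F(x)=0$. Otherwise let $j$ be minimal with $x\in B_{i_j}$. For $l<j$ we have $\nabla g_l(x)=0$. For $l>j$ we have $|\nabla g_l(x)|\le1/t$, by~\eqref{eq:nested} with $l-1$ in place of $l$. Thus $|\nabla F(x)|\le5+1$. It follows that $F/6\in\GG$, and $\mu(F/6)>t\alpha/12=1/\alpha$.
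\end{proof}

\section{Beyond Bourgain's bound}

Here we prove Theorem~\ref{thm:upper}. The notation of Section~\ref{sec:setup} is no longer in force.

Given convex bodies $Q_1,\ldots,Q_T\subset\R^n$, say that $x\in\R^n$ \emph{fluctuates} on $W\subset[T]$ if there are $k,l\in W$ with $x\in Q_k$ and $x\notin(1+1/n)Q_l$.

\begin{lemma}\label{lem:bodies}
Let $b,d,T\in\N$ satisfy $d\ge2$ and $T\ge H\eqdef2^n(6^4bdn)^d$. Let $B,Q_1,\ldots,Q_T\subset\R^n$ be origin-symmetric convex bodies with $B\subset Q_k\subset dB$ for all $k$. Suppose that no point fluctuates on more than $b$ pairwise disjoint subintervals of $[T]$. Then there is $W\subset[T]$ with $|W|\ge T/H$ and
$$
\vol\Big(\bigcup_{k\in W}Q_k\Big)\le6\min_{k\in W}\vol(Q_k).
$$
\end{lemma}

\begin{proof}
Normalize so that $\vol(B)=1$. For $i\in[d]$, round $\vol(Q_k\cap iB)\in[1,d^n]$ down to a power of $2$. As $k$ varies, at most $(nd)^d$ sequences arise. So there are $W_1\subset[T]$ with $|W_1|\ge T/(nd)^d$ and numbers $1=V_1\le\cdots\le V_d$ such that
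\begin{equation}\label{eq:profile}
\forall\,(k,i)\in W_1\times[d],\qquad V_i\le\vol(Q_k\cap iB)\le2V_i.
\end{equation}
Put $V_0=2^{-n}$ and $R_i=6^3V_i^2/(V_{i-1}V_{i+1})$ for $i\in[d-1]$. The products of these ratios telescope:
\begin{equation}\label{eq:telescope}
\prod_{l=1}^i(6bR_l)=(6^4b)^i\frac{V_1V_i}{V_0V_{i+1}}\le2^n(6^4b)^d.
\end{equation}

Write $\mathsf U(W)=\bigcup_{k\in W}Q_k$ and $\mathsf I(W)=\bigcap_{k\in W}Q_k$. We shall construct $W_1\supseteq\cdots\supseteq W_d$ with $|W_{i+1}|\ge|W_i|/(6bR_i)$ and
\begin{equation}\label{eq:induction}
\vol\big(\mathsf U(W_i)\cap iB\big)\le6V_i,\qquad\vol\big(\mathsf I(W_i)\cap iB\big)\ge\frac{V_i}6.
\end{equation}
By~\eqref{eq:profile} and~\eqref{eq:telescope}, the set $W=W_d$ is then as required.

For $i=1$, \eqref{eq:induction} is immediate. Suppose that $W_1,\ldots,W_i$ have been constructed and $i<d$. We claim that
\begin{equation}\label{eq:extrapolate}
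\vol\big(\mathsf U(W_i)\cap(i+1)B\big)\le\frac{6^3V_i^2}{V_{i-1}}=R_iV_{i+1}.
\end{equation}
If $i=1$, this holds because $\vol(2B)=1/V_0$. If $i\ge2$, then the convexity of each $Q_k$ gives
$$
\tfrac12\big(\mathsf U(W_i)\cap(i+1)B\big)+\tfrac12\big(\mathsf I(W_{i-1})\cap(i-1)B\big)\subset\mathsf U(W_i)\cap iB.
$$
Now~\eqref{eq:extrapolate} follows from~\eqref{eq:induction} and the Brunn--Minkowski inequality $\vol(\frac12E+\frac12E')^2\ge\vol(E)\vol(E')$, which is valid for all compact sets $E,E'$.

By~\eqref{eq:profile} and~\eqref{eq:extrapolate} we have $R_i\ge1$, so $q=\lceil2bR_i\rceil$ is at most $3bR_i$. By~\eqref{eq:telescope} and $T\ge H$, we have $|W_i|\ge6bR_i$. We can therefore split $W_i$ into $q$ consecutive blocks, each of size at least $|W_i|/(6bR_i)$. Every point fluctuates on at most $b$ blocks. By~\eqref{eq:extrapolate} and averaging, some block $W_{i+1}$ satisfies
$$
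\vol\Big(\big(\mathsf U(W_{i+1})\cap(i+1)B\big)\smallsetminus\big(1+\tfrac1n\big)\mathsf I(W_{i+1})\Big)\le\frac{bR_iV_{i+1}}q\le\frac{V_{i+1}}2.
$$
Together with~\eqref{eq:profile}, this gives
$$
V_{i+1}\le\vol\big(\mathsf U(W_{i+1})\cap(i+1)B\big)\le\frac{V_{i+1}}2+e\vol\big(\mathsf I(W_{i+1})\cap(i+1)B\big)\le\Big(\frac12+2e\Big)V_{i+1}.
$$
Since $\frac12+2e<6$, both parts of~\eqref{eq:induction} follow for $i+1$.
\end{proof}

The next lemma is the smoothing step of~\cite{Bou87,Beg99}, stated in terms of martingales.

\begin{lemma}\label{lem:martingale}
Let $\dim X=n$, $\e\in(0,1/12]$, $1\le D\le2\sqrt n$ and $T\in\N$. Put $\theta=\e/(40n^2)$ and $\rho=\theta^2$. Let $\NN$ be a $\delta$-net of $B_X$ with $\delta\le\rho^{T+4}$, and suppose that $f:\NN\to Y$ satisfies $\|x-y\|\le\|f(x)-f(y)\|\le D\|x-y\|$. Then there is a martingale $(A_k,\mathscr F_k)_{k=1}^{T+1}$ of linear operators from $X$ to the span of $f(\NN)$ such that $\|A_k\|\le(1+\e)D$ for all $k$, and for $k\in[T]$ and every unit vector $u\in X$,
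\begin{equation}\label{eq:drift}
\E\big[\|A_{k+1}u\|\ \big|\ \mathscr F_k\big]\ge1-\e.
\end{equation}
\end{lemma}

\begin{proof}
Compose $f$ with a measurable nearest point map to get $g:B_X\to Y$ with
\begin{equation}\label{eq:rough}
\|x-y\|-2\delta\le\|g(x)-g(y)\|\le D(\|x-y\|+2\delta).
\end{equation}
Let $\nu_s$ be the uniform probability density on $sB_X$. If $\|v\|\le s$, then the intersection of $sB_X$ and $v+sB_X$ contains $(s-\|v\|)B_X$. So for every $v$,
\begin{equation}\label{eq:shift}
\|\nu_s(\cdot-v)-\nu_s\|_{L_1}\le\frac{2n\|v\|}s.
\end{equation}

Put $s=\rho^{T+2}$, and define $G=g*\nu_s$ on $\frac34B_X$ and $F=G*\nu_s$ on $\frac23B_X$. For $\|v\|\le s$, the difference $G(x+v)-G(x)$ is the integral of $g(x+y)-g(x)$ against $\nu_s(y-v)-\nu_s(y)$. By~\eqref{eq:rough} and~\eqref{eq:shift}, $G$ is therefore $8nD$-Lipschitz. Hence $F'=G'*\nu_s$ is $(16n^2D/s)$-Lipschitz. Also, $F$ inherits the upper bound in~\eqref{eq:rough}. Comparing $F'$ with difference quotients of step $\rho s$, we find that on $\frac12B_X$,
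$$
\|F'\|\le D\Big(1+\frac{2\delta}{\rho s}+16n^2\rho\Big)\le(1+\e)D.
$$

Let $\xi_1,\ldots,\xi_{T+1}$ be independent, with $\xi_k$ uniform on $\rho^kB_X$, and let $\mathscr F_k=\sigma(\xi_1,\ldots,\xi_k)$. For $x\in\frac14B_X$ put
$$
F_k(x)=\E F(x+\xi_{k+1}+\cdots+\xi_{T+1}),\qquad\text{and set}\qquad A_k=F_k'(\xi_1+\cdots+\xi_k).
$$
Then $A_k=\E[F'(\xi_1+\cdots+\xi_{T+1})\,|\,\mathscr F_k]$ is a martingale with the stated norm bound.

The value $F_k(x)$ is an average of $g$ over points within $2\rho^{k+1}$ of $x$, so $\|F_k(x)-g(x)\|\le4D\rho^{k+1}$. Put $\ell=\theta\rho^k$. By~\eqref{eq:rough}, every unit vector $u$ and every $x\in\frac18B_X$ satisfy
$$
\frac1\ell\int_0^\ell\|F_k'(x+ru)u\|\,\mathrm dr\ge\frac{\|F_k(x+\ell u)-F_k(x)\|}\ell\ge1-10D\theta.
$$
Substitute $x=\xi_1+\cdots+\xi_k$ and integrate over $\xi_k$. By~\eqref{eq:shift}, removing the shift $ru$ changes the result by at most $2n\theta(1+\e)D$. Since $10D\theta+2n\theta(1+\e)D\le\e$, this proves~\eqref{eq:drift} with $k-1$ in place of $k$.
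\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Fix $\e\in(0,1/12]$, and define
$$
\Lambda=3\sqrt n,\quad\eta=\frac\e n,\quad a=\Big\lceil\frac{2\Lambda^2}{\eta^2}\Big\rceil,\quad j=2+\Big\lceil n\log_2\frac{3\Lambda}\eta\Big\rceil,\quad b=aj,\quad d=\lceil2\Lambda\rceil.
$$
Let $H$ be as in Lemma~\ref{lem:bodies} and put $T=\lceil7bH\e^{-n}\rceil$. Since $b\le(n/\e)^{O(1)}$ and $d\lesssim\sqrt n$, we have $T\le\e^{-O(n)}$. With $\rho$ as in Lemma~\ref{lem:martingale}, it follows that $\delta\eqdef\rho^{T+4}\ge\exp(-\e^{-O(n)})$. We shall show that every $\delta$-net $\NN$ of $B_X$ satisfies $c_Y(\NN)\ge(1-7\e)c_Y(X)$. The theorem then follows on replacing $\e$ by $\e/7$.

By the theorems of John and Dvoretzky, $c_Y(\NN)\le c_Y(X)\le\sqrt n$. Fix $D\in(c_Y(\NN),2\sqrt n]$ and take the martingale of Lemma~\ref{lem:martingale}. For a unit vector $u$, the process $Z_k=\|A_ku\|$ is a submartingale with values in $[0,\Lambda]$. Call $k\in[T]$ a \emph{low time} of $u$ if $Z_k\le1-2\e$. Define the \emph{jump times} $\sigma_1<\sigma_2<\cdots$ of $u$, for as long as they exist, by $\sigma_0=1$ and
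$$
\sigma_{i+1}=\min\{k>\sigma_i:\ |Z_k-Z_{\sigma_i}|\ge\eta\}.
$$

At a low time, the conditional expectation of the next increment is at least $\e$, by~\eqref{eq:drift}. Also, any stopping times $\sigma\le\sigma'\le T+1$ satisfy $\E[(Z_{\sigma'}-Z_\sigma)^2|\mathscr F_\sigma]\le\E[Z_{\sigma'}^2-Z_\sigma^2|\mathscr F_\sigma]$. So the expected number of times of each kind is at most $\Lambda^2/\eta^2\le a/2$. The same bound holds for the number of later times of that kind, conditionally on the past at any one of them. By $j$ successive applications of Markov's inequality, each count exceeds $b$ with probability at most $2^{-j}$.

Let $\Sigma$ be an $(\eta/\Lambda)$-net of the unit sphere of $X$, so that $|\Sigma|\le(3\Lambda/\eta)^n\le2^{j-2}$. By a union bound, we can fix a realization of the martingale in which every $u\in\Sigma$ has at most $b$ low times and at most $b$ jump times. Put
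$$
B=\frac1\Lambda B_X\qquad\text{and}\qquad Q_k=\{x\in2B_X:\ \|A_kx\|\le1\}.
$$
Then $B\subset Q_k\subset dB$. If $x$ fluctuates on an interval, then $\|A_kx\|/\|x\|$ varies by more than $1/(2n)$ on it. For a point $u\in\Sigma$ nearest to $x/\|x\|$, the quantity $\|A_ku\|$ then varies by more than $1/(2n)-2\eta\ge2\eta$, so the interval contains a jump time of $u$. Thus Lemma~\ref{lem:bodies} applies, and it gives a set $W$ with $|W|\ge7b\e^{-n}$.

Suppose that for each $k\in W$ there is a unit vector $u_k$ with $\|A_ku_k\|\le1-6\e$. Every $x\in u_k+\e Q_k$ satisfies $\|A_kx\|\le1-5\e$ and $1-2\e\le\|x\|\le2$. Hence $x\in Q_k$ and $\|A_kx\|\le(1-3\e)\|x\|$. So $k$ is a low time of any point of $\Sigma$ nearest to $x/\|x\|$. It follows that no point lies in more than $b$ of the sets $u_k+\e Q_k$, and therefore
$$
\e^n\sum_{k\in W}\vol(Q_k)\le b\vol\Big(\bigcup_{k\in W}Q_k\Big)\le6b\min_{k\in W}\vol(Q_k).
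$$
This contradicts $|W|\ge7b\e^{-n}$. Consequently, some $A_k$ satisfies
$$
\forall\,x\in X,\qquad(1-6\e)\|x\|\le\|A_kx\|\le(1+\e)D\|x\|.
$$
Letting $D$ decrease to $c_Y(\NN)$ gives $c_Y(\NN)\ge(1-7\e)c_Y(X)$.
\end{proof}

\end{document}
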